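\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\title{Generalized polygons with three points per line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\maketitle
\begin{abstract}
We show that generalized hexagons with three points on each line are finite,
and for every even $n\geq 16000$ we construct infinite generalized $n$-gons
with three points on each line.
\end{abstract}

\section{Introduction}

A generalized $n$-gon is a point-line geometry whose incidence graph has
diameter $n$ and girth $2n$. If it is thick, then it has an order $(s,t)$:
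each line carries $s+1$ points and each point lies on $t+1$ lines. For odd
$n$ the two parameters are equal. For even $n\geq 4$, Tits asked whether one
of them can be finite while the other is infinite, see \cite{VM}, Appendix~E,
Problem~5, and \cite{Th}. The first case of this question is $s=2$: must a
generalized polygon with three points on each line be finite? For quadrangles
the answer is yes by a result of Cameron \cite{Ca}, which was extended to
$s=3$ by Brouwer \cite{Br} and Kantor and to $s=4$ by Cherlin \cite{Ch}. The
case of hexagons with $s=2$ is singled out in \cite{VM}. Here Bishnoi and De
Bruyn \cite{BDB1} proved finiteness under the assumption that there is a
subhexagon of order $(2,2)$, see also \cite{BDB2}. We know of no published
result which decides the question for any even $n>4$.

We show that the answer depends on $n$. A generalized hexagon with three
points on each line is always finite (Theorem~\ref{t:hexagon}), so the
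classification by Cohen and Tits \cite{CT} needs no finiteness assumption. On
the other hand, for every even $n\geq 16000$ and every infinite cardinal $t$
there is a generalized $n$-gon of order $(2,t)$ (Theorem~\ref{t:polygon} and
Corollary~\ref{c:cardinals}). This decides the question for all but finitely
many $n$. We have not tried to optimize the bound, and the even values with
$8\leq n<16000$ remain open.

The free polygons of Tits \cite{Ti} and Tent's polygons of finite Morley rank
\cite{Te} are built by repeatedly attaching paths between distant elements.
When lines are not allowed to grow, a path from a point to a line has to end
in one of three given points, and all three choices may close a short cycle.
To avoid this we use a relation resembling one in the construction of building-like geometries
by M\"uller and Tent \cite{MT}. Their finite structures carry an additional
edge relation, between points and planes, which in the limit is a composite of
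incidences. At a finite stage such an edge need not be induced by a line. In
the same way, our finite structures record which pairs of points are going to
be at distance $n/2-1$ before there is a path inducing this distance. The main
work is to extend this relation when such a path is attached. The relation
gives each point a valuation of the kind studied by De Bruyn \cite{DB}, and
the extension of these valuations turns out to be a tiling problem in the
square grid.

Unlike \cite{MT} we use no predimension function, and our polygons cannot have
finite Morley rank: a parity law forces every infinite polygon with three
points on each line to have the independence property. The same law is the
main obstacle in the tiling problem, and in hexagons it leads to a direct
contradiction. It is expressed through a labelling of the points opposite a
given point which goes back to \cite{Ca} and \cite{CT}.

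\section{Construction of the polygons}

Throughout this section $m\geq 8000$ is an integer and $n=2m$. All lines have
three points and are identified with their sets of points. All intervals are
intervals of integers.

A \emph{path} of length $\ell$ is a sequence
$y_0,M_1,y_1,\ldots,M_\ell,y_\ell$ of distinct points and lines with
$y_{j-1},y_j\in M_j$. Cycles are defined in the same way, with $y_\ell=y_0$.
We call the $y_j$ the \emph{joints} of the path and write $y_j'$ for the third
point of $M_j$. The distance $d(x,y)$ is the length of a shortest path from
$x$ to $y$.

An \emph{ear} on a geometry $\G$ is a path in a larger geometry whose lines
are not in $\G$, whose $2\ell+1$ points are distinct, and whose only points in
$\G$ are either $y_0$ or else $y_0$ and $y_\ell$. The ear is called
\emph{open} in the first case and \emph{closed} in the second. Its other
points are called \emph{new}. Let $\G_0$ consist of the points and lines of an
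open ear of length $m+1$ on a single point.

\begin{definition}\label{d:K}
The class $\K$ consists of the finite geometries $\G$ with a symmetric
function $D$ from pairs of points to $[0,m]$ such that the following hold:
\begin{enumerate}
\item $\G$ has no cycles of length less than $2m$, and it is obtained from
$\G_0$ by attaching a specified sequence of closed ears of length $m-1$, its
\emph{links};
\item $D(x,y)=d(x,y)$ if $d(x,y)\leq m$, and $D(x,y)\geq m-1$ otherwise;
\item for every point $x$ and line $M$ there is a point $\pr_M(x)\in M$ such
that $D(x,y)=D(x,\pr_M(x))+1$ for the other two points $y\in M$;
\item for every point $x$, any $2100$ consecutive joints of a link include a
joint $y$ with $D(x,y)<m$.
\end{enumerate}
\end{definition}

We call $\pr_M(x)$ the \emph{projection} of $x$ to $M$, and we call $x,y$
\emph{opposite} if $D(x,y)=m$. In analogy with \cite{MT}, a pair with
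$D(x,y)=m-1$ is \emph{induced} if $d(x,y)=m-1$. A non-induced pair satisfies
$d(x,y)\geq m+1$.

\begin{remark}\label{r:start}
The class $\K$ is not empty. In $\G_0$ the only pairs at distance more than
$m$ consist of one of $y_0,y_1'$ and one of $y_{m+1},y'_{m+1}$. It suffices to
give the value $m-1$ to two disjoint such pairs and the value $m$ to the other
two.
\end{remark}

\begin{lemma}\label{l:valley}
Let $x$ be a point of $\G\in\K$.
\begin{enumerate}
\item If $z$ is not opposite $x$, then $z=\pr_M(x)$ for all but at most one of
the lines $M$ through $z$.
\item If no joint of a path is opposite $x$, then $D(x,y_j)$ first decreases
by one at each step, then stays constant for at most one step, and then
increases by one at each step. Each of these phases may be empty.
\end{enumerate}
\end{lemma}
\begin{proof}
If $z\in M$ and $z\neq\pr_M(x)$, then $d(x,\pr_M(x))\leq m-2$, so $M$ is the
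last line of a path of length at most $m-1$ from $x$ to $z$. Two such lines
would give a cycle of length less than $2m$. This proves 1. In particular, if
$y_j\neq\pr_{M_j}(x)$, then $y_j=\pr_{M_{j+1}}(x)$. So a step which does not
decrease $D(x,\cdot)$ is followed by one which increases it, proving 2.
\end{proof}

Our aim is to make a non-induced pair induced without leaving $\K$. Until the
end of the proof of Proposition~\ref{p:extension} we fix $\G\in\K$ and a
non-induced pair $p,q$. Let $\G'$ arise from $\G$ by attaching a link with
joints $p=x_0,\ldots,x_{m-1}=q$ and lines $\{x_{i-1},x_i,x_i'\}$. We refer to
the elements of $[0,m-1]$ as \emph{positions}. For a point $z$ of $\G$ put
\[a(z)=m-D(p,z),\qquad b(z)=D(q,z)-1,\qquad W(z)=[a(z),b(z)].\]
We call $W(z)$ the \emph{window} of $z$ and
\[g(z)=b(z)-a(z)+1=D(p,z)+D(q,z)-m\]
its \emph{width}. The windows of $p$ and $q$ are empty.

\begin{lemma}\label{l:width}
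If $z\neq p,q$, then $g(z)\geq 1$.
\end{lemma}
\begin{proof}
If $D(p,z)$ and $D(q,z)$ are at most $m-2$, they are true distances and their
sum is at least $d(p,q)\geq m+1$. So by symmetry assume $D(p,z)\geq m-1$. The
claim is clear unless $z$ is collinear with $q$. In that case the line $qz$
contains no point at distance at most $m-2$ from $p$. Hence $q$ is the
projection of $p$ to this line and $D(p,z)=m$.
\end{proof}

For a line $M$ put $W(M)=[\min_{z\in M}a(z),\max_{z\in M}b(z)]$. For $z\in M$,
the window $W(z)$ arises from $W(M)$ by removing the first element if
$z=\pr_M(p)$ and the last element if $z=\pr_M(q)$. A set of integers is
\emph{sparse} if it has no two consecutive elements.

\begin{definition}
A \emph{trace} of a point $z\in\G$ is a set $Z$ of positions which contains
all positions outside $W(z)$ and for which $Z\cap W(z)$ is sparse and contains
neither end of $W(z)$. If traces are given for the three points of a line $M$,
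we say that $M$ is \emph{tiled} if they induce a partition of $W(M)$.
\end{definition}

\begin{remark}\label{r:tiled}
\begin{enumerate}
\item Tiling $M$ amounts to partitioning $W(M)$ into three sparse sets,
possibly empty and indexed by the points of $M$, such that the first element
goes to $\pr_M(p)$ and the last element goes to $\pr_M(q)$.
\item Suppose that traces $Z,Z'$ are given for two points of $M$, that
$Z\cap Z'\cap W(M)=\emptyset$, and that $Z\cup Z'$ meets every pair of
consecutive elements of $W(M)$. Then the rest of $W(M)$ defines a trace of the
third point, and $M$ is tiled. Indeed, the conditions on the first and last
element hold automatically.
\end{enumerate}
\end{remark}

The next lemma explains these definitions:

\begin{lemma}\label{l:traces}
Suppose that every point $z\in\G$ is given a trace $Z(z)$ and that all lines
of $\G$ are tiled. Then $D$ extends to $\G'$ in such a way that conditions
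1--3 of Definition~\ref{d:K} hold and, for $z\in\G$,
\begin{enumerate}
\item $x_i$ is opposite $z$ if and only if $i\notin Z(z)$;
\item $x_i'$ is opposite $z$ if and only if exactly one of $i-1,i$ lies in
$Z(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A new cycle contains the whole link and a path from $p$ to $q$ in $\G$, so it
has length at least $2m$. For two new points let $D$ be their distance along
the link, which is their distance in $\G'$. For $z\in\G$ put
\[D(x_i,z)=\begin{cases}
D(p,z)+i & \mbox{if } i<a(z),\\
D(q,z)+m-1-i & \mbox{if } i>b(z),\\
m-1 & \mbox{if } i\in W(z)\cap Z(z),\\
m & \mbox{if } i\in W(z)\setminus Z(z).
\end{cases}\]
The first two cases overlap only if $z\in\{p,q\}$, and there they agree. For
$z\neq p,q$ the first formula also holds at $i=a(z)$ and the second at
$i=b(z)$. In particular the values at $i=0$ and $i=m-1$ are the old ones. The
numbers $D(x_{i-1},z)$ and $D(x_i,z)$ either differ by one or are both equal
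to $m$. Let $D(x_i',z)$ be their maximum in the first case and $m-1$ in the
second. This gives the two statements about opposite points, and condition 3
for the new lines.

Let $M$ be a line of $\G$ and $W(M)=[a,b]$. If $i<a$, then $D(x_i,\cdot)$
equals $D(p,\cdot)+i$ on $M$, and if $i\leq a$, then so does $D(x_i',\cdot)$.
The points $x_i,x_i'$ with $i>b$ are treated symmetrically. If $i\in W(M)$,
then $D(x_i,\cdot)$ takes the values $m-1,m,m$ on $M$ because $M$ is tiled. If
$i-1,i\in W(M)$, then these positions lie in the traces of two different
points of $M$, so $D(x_i',\cdot)$ takes the same three values. This proves
condition 3.

For condition 2 we keep the notation $d$ for the distance in $\G$. A path of
length at most $m$ between points of $\G$ which uses the link joins $p$ to
$q$, or one of them to a point collinear with the other. Here $D$ has the
correct value by Lemma~\ref{l:width}. Now let $x\in\{x_i,x_i'\}$ be new and
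$z\in\G$. If $i+d(p,z)\leq m$, then $z\neq q$ and $i\leq a(z)$, so
$D(x,z)=i+d(p,z)$. The symmetric statement holds for $q$. Since every path
from $x$ to $z$ passes through $p$ or $q$, we see that $D(x,z)$ equals the
distance in $\G'$ whenever the latter is at most $m$. Finally, a value
$D(x,z)\leq m-2$ can only come from the first two formulas, with
$D(p,z)\leq m-2$ or $D(q,z)\leq m-2$ respectively, so it is the length of a
path in $\G'$.
\end{proof}

We will choose the traces one ear at a time. The basic operation is the
following. Let $X$ be a subset of a finite interval $I$. A \emph{gap} of $X$
is a maximal interval in $I\setminus X$. It is \emph{isolated} if it has the
form $\{i\}$ with $i-1,i+1\in X$. A \emph{splitting} for $X$ is a partition of
$I\setminus X$ into two sparse sets $Y,Y'$. Thus a splitting is obtained by
deciding, independently for each gap, whether $Y$ receives its even or its odd
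elements. The splitting is \emph{balanced} if the isolated gaps, in increasing
order, go alternately to the two sets. In a balanced splitting we are free to
make the decision on all non-isolated gaps and on one isolated gap.

\begin{lemma}\label{l:balanced}
If $X$ is sparse and $(Y,Y')$ is balanced, then any six consecutive elements
of $I$ include an element of $Y$ and an element of $Y'$.
\end{lemma}
\begin{proof}
This is clear if two consecutive ones lie outside $X$. Otherwise they lie
alternately in and outside $X$, so they include two successive isolated gaps.
\end{proof}

We call a trace \emph{dense} if it meets every interval of six positions. For
a trace $Z$ of $z$ let $Z^\circ=\{i-a(z)\colon i\in Z\cap W(z)\}$. We call $Z$
\emph{safe} unless
\begin{itemize}
\item $g(z)\geq 3$ and $Z^\circ=\emptyset$, or
\item $g(z)=5$ and $Z^\circ=\{2\}$, or
\item $g(z)=7$ and $Z^\circ=\{2,4\}$.
\end{itemize}
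A line $M$ through $z$ is \emph{critical} for $z$ if $z$ is neither $\pr_M(p)$
nor $\pr_M(q)$.

\begin{lemma}\label{l:step}
Let $z\in M$ have a trace $Z$, and suppose that the other two points of $M$
are different from $p$ and $q$. If $Z$ is safe or $M$ is not critical for $z$,
then these two points have dense traces such that $M$ is tiled. If one of them
is the projection of both $p$ and $q$, its trace can be chosen to be safe.
\end{lemma}
\begin{proof}
Put $I=W(M)$ and $X=Z\cap I$, a sparse set. If $X=\emptyset$, then $M$ is
critical for $z$ and $|I|=g(z)\leq 2$. By Lemma~\ref{l:width} the two
projections are then different and $|I|=2$, so we can give one position to
each. If $X\neq\emptyset$, the ends of $I$ are not in a common gap. Hence
there is a balanced splitting as required by Remark~\ref{r:tiled}.1, and the
resulting traces are dense by Lemma~\ref{l:balanced}.

Now let $y\neq z$ be the projection of both $p$ and $q$, and let $Y$ be its
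part of the splitting. Then $Z$ is safe. Shift the positions so that
$I=W(z)=[0,g-1]$. Then $X=Z^\circ$, $W(y)=[1,g-2]$ and $0,g-1\in Y$. We may
assume $g\geq 5$. If $g$ is odd, give the even elements of all non-isolated
gaps to $Y$.

If $g\geq 8$, then $Y$ meets $W(y)$ by density. If $g=9$, moreover $Y$ does
not contain both $3$ and $5$, as these would be successive isolated gaps. If
$g\in\{5,7\}$, then $X$ misses an even element of $[2,g-3]$ because $Z$ is
safe, and we can put this element into $Y$. If $g=6$ and $2,3\notin X$, then
$Y$ contains $2$ or $3$. If $g=6$ and, say, $2\in X$, then either $\{3\}$ is
an isolated gap, which we give to $Y$, or $[3,5]$ is a gap and again $3\in Y$.
In all cases the trace of $y$ is safe.
\end{proof}

We refer to an application of Lemma~\ref{l:step} as an \emph{ordinary step}.
For closed ears we also have to connect two given traces. The next two lemmas
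do this, first when the windows stay narrow and then when they are wide.

\begin{lemma}\label{l:narrow}
Let $y_0,\ldots,y_6$ be the joints of a path avoiding $p,q$ such that at each
step $D(p,\cdot)$ increases and $D(q,\cdot)$ decreases. Then any traces of
$y_0$ and $y_6$ extend to traces of all points of the path which tile its
lines.
\end{lemma}
\begin{proof}
All joints have the same width $g$, and each step shifts the window by $-1$.
For sparse sets $A,B\subseteq[1,g-2]$ write $A\to B$ if the sets
\[\{-1\}\cup A\qquad\mbox{and}\qquad (B-1)\cup\{g-1\}\]
are disjoint and their union meets every pair of consecutive elements of
$[-1,g-1]$. By Remark~\ref{r:tiled}.2 we have to connect any $A$ to any $B$ by
six arrows.

Let $O$ be the set of odd elements of $[1,g-2]$. For every $B$ we have
$\{i\in O\colon i+1\notin B\}\to B$. Applying this twice gives
$O\to B_1\to B$ for some $B_1$, and also $O\to O$. The reflection
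$i\mapsto g-1-i$ reverses arrows. So $A\to A_1\to\bar O$ for some $A_1$, where
$\bar O$ is the reflection of $O$. It remains to connect $\bar O$ to $O$ by
two arrows. If $g$ is odd or $g=2$, then $\bar O=O$. If $g=4$, then
$\bar O\to O\to O$. If $g\geq 6$ is even, then
\[\bar O=\{2,4,\ldots,g-2\}\to\{1,g-2\}\to\{1,3,\ldots,g-3\}=O.\qedhere\]
\end{proof}

A \emph{block} is a subpath of length $27$ of an ear in $\G$ all of whose
joints have width at least $70$.

\begin{lemma}\label{l:block}
Let $y_0,\ldots,y_{27}$ be the joints of a block and let $Z_0,Z_{27}$ be dense
traces of its ends. Suppose that
\begin{enumerate}
\item[(P)] if all joints are opposite $p$, then exactly one of $Z_0,Z_{27}$
contains $1$;
\item[(Q)] if all joints are opposite $q$, then exactly one of $Z_0,Z_{27}$
contains $m-2$.
\end{enumerate}
Then the remaining points have traces which tile the lines of the block, such
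that the following hold, where $Z_j$ is the trace of $y_j$:
\begin{enumerate}
\item each trace meets every interval of $40$ positions, and hence is safe;
\item each $i\in[1,m-2]$ lies in some $Z_j$;
\item for each $i\in[1,m-1]$ some $Z_j$ contains both or neither of $i-1,i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $a_j=a(y_j)$ and $b_j=b(y_j)$. These change by at most one at each step.
Let $\alpha=\max a_j$ and $\beta=\min b_j$, and put
\[i_0=\alpha+3,\qquad i_1=\beta-3,\qquad I=[i_0,i_1].\]
Since $b_0-a_0\geq 69$ we have $|I|\geq 10$. We think of the $Z_j$ as columns
and of the sets $X_i=\{j\colon i\in Z_j\}\subseteq[0,27]$ as rows. We first
choose the rows with $i\leq i_0$ and $i\geq i_1$, and then fill $I$ by
columns. By Remark~\ref{r:tiled}.2 the third points will be determined by the
joints.

\medskip\noindent
{\bf The outer rows.} For $i\leq\min a_j$ we must have
$X_i=\{j\colon a_j>i\}$. Given $X_i$ with $\min a_j\leq i<i_0$, we choose a
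splitting $(Y,Y')$ for $X_i$ in $[0,27]$ and put
\[X_{i+1}=Y\cup\{j\colon a_j>i+1\}.\]
Then $X_i\cap X_{i+1}=\{j\colon a_j>i+1\}$, as the definition of a trace
requires. If $j-1,j\in X_{i+1}$, then both $a_{j-1}$ and $a_j$ exceed $i+1$,
because elements of $Y$ have $a_j\leq i$. So $i+1\notin W(M_j)$ in this case.
If $j-1,j\notin X_i$, then one of them is in $Y$. Thus the conditions of
Remark~\ref{r:tiled}.2 hold in these rows.

We also need $X_{i+1}$ to agree with $Z_0$ and $Z_{27}$. If $0\in X_i$,
agreement with $Z_0$ is automatic. Otherwise it prescribes the decision on the
gap containing $0$. The same holds for $27$. So we can choose a suitable
balanced splitting whenever $X_i\neq\emptyset$. This is the case for
$i<\alpha$.

Suppose $\alpha>0$. By Lemma~\ref{l:valley} no three consecutive $a_j$ equal
$\alpha$, so $X_{\alpha-1}$ is defined, is non-empty and has no three
consecutive elements. It therefore has a gap with at least two elements or two
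isolated gaps. Hence both parts of its balanced splitting are non-empty. So
$X_\alpha$ is non-empty and sparse, and we can use a balanced splitting once
more. If $\alpha=0$, then $X_0=\emptyset$, and (P) says exactly that one of
its two splittings agrees with $Z_0$ and $Z_{27}$. In both cases the splitting
defining $X_{\alpha+1}$ has the following property by Lemma~\ref{l:balanced}:
\begin{equation}\label{e:margins}
\mbox{both }Y\mbox{ and }Y'\mbox{ meet both }[0,5]\mbox{ and }[22,27].
\end{equation}

Put $J=[6,21]$. For $i=\alpha+1$ and then for $i=\alpha+2$, take a balanced
splitting for $X_i$ which agrees with $Z_0$ and $Z_{27}$, and modify it so
that on every gap meeting $J$ the set $Y$ receives the elements congruent to
$i+1$ modulo~$2$. By (\ref{e:margins}) for the previous row, these gaps
contain neither $0$ nor $27$. No isolated gap outside $J$ is changed, so the
proof of Lemma~\ref{l:balanced} gives (\ref{e:margins}) again. After the first
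of these two steps all elements of $X_{\alpha+2}\cap J$ have the parity of
$\alpha$. Hence after the second step
\begin{equation}\label{e:phase}
X_i\cap J=\{j\in J\colon j\equiv i \bmod 2\}
\end{equation}
holds for $i=i_0$. We choose the rows with $i\geq i_1$ symmetrically, using
(Q), so that (\ref{e:phase}) holds for $i=i_1$ as well.

Assertions 2 and 3 hold for $i<\alpha$, as any $j$ with $a_j=\alpha$ shows.
They hold for $\max(\alpha,1)\leq i\leq i_0$ because both parts of the
splitting defining $X_i$ are non-empty. The rows from $i_1$ on are symmetric.

\medskip\noindent
{\bf The columns.} We now define the sets $C_j=Z_j\cap I$, for which
membership of $i_0$ and $i_1$ has already been decided. The set $C_0$ is
non-empty as $Z_0$ is dense. For $j=1,\ldots,8$ let $C_j$ be the part $Y$ of a
balanced splitting for $C_{j-1}$ in $I$ which agrees with the rows $i_0$ and
$i_1$. This is possible since $C_{j-1}\neq\emptyset$ by
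Lemma~\ref{l:balanced}.

Call $i$ \emph{in phase} for column $j$ if $i\equiv j\bmod 2$. For $j=7,8$ we
let $C_j$ receive the elements in phase on all non-isolated gaps. By
(\ref{e:phase}) this agrees with the rows $i_0$ and $i_1$. An element of $C_7$
which is out of phase is an isolated gap of $C_6$. As the splitting is
balanced, no two such elements differ by $2$. So all isolated gaps of $C_7$
are in phase for column $8$, and hence so are all elements of $C_8$. We define
$C_{26},\ldots,C_{19}$ in the same way, starting from $C_{27}$. Then all
elements of $C_{19}$ are in phase.

For $9\leq j\leq 18$ put
\[H_j=\{i\colon i_0<i<i_1,\ i\equiv 3j\bmod 8\}.\]
Let $C_j$ consist of the elements of $I$ which are in phase, except that we
omit
\begin{itemize}
\item all of $H_j$, if $10\leq j\leq 17$;
\item those $i\in H_9$ with $i-1,i+1\in C_8$, if $j=9$;
\item those $i\in H_{18}$ with $i-1,i+1\in C_{19}$, if $j=18$.
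\end{itemize}
Neighbouring columns are disjoint by parity. No element of $H_j$ is adjacent
to an element of $H_{j+1}$. Together with the last two clauses this shows that
$C_{j-1}\cup C_j$ meets every pair of consecutive elements of $I$ for
$9\leq j\leq 19$. So all lines of the block are tiled.

As $j$ runs through $[10,17]$, the number $3j$ runs through all residues
modulo~$8$. Hence every $i\in I$ lies in one of these columns. Moreover, every
$i$ with $i_0<i<i_1$ is omitted from one of them, which then contains none of
$i-1,i,i+1$. This completes the proof of 2 and 3.

For 1 we note that each trace meets every interval of ten elements of $I$. For
points obtained from balanced splittings this is Lemma~\ref{l:balanced}, and
for $y_9,\ldots,y_{18}$ it is clear. The traces of $y'_{10},\ldots,y'_{18}$
each contain some $H_j$. The trace of $y'_9$ meets $\{i-1,i,i+1\}$ for every
$i\in H_9$, and similarly for $y'_{19}$ and $H_{18}$. Finally, every trace
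contains all positions except possibly those in $[i_0-30,i_1+30]$. So it meets
every interval of $40$ positions.
\end{proof}

The order in which $\G$ was built is not suitable for choosing the traces,
since $p$ and $q$ have to come first. We therefore rearrange it:

\begin{lemma}\label{l:ears}
The geometry $\G$ can be built from the two points $p,q$ by attaching ears
such that the following hold:
\begin{enumerate}
\item the first ear joins $p$ to $q$, and every other closed ear is a subpath
of a link;
\item every closed ear has length at least $2665$;
\item the joints of each link are covered by at most three of its subpaths,
each of which is a subpath of an ear;
\item if $y$ is a new point of an ear and $r\in\{p,q\}$ satisfies
$d(r,y)\leq 200$, then a shortest path from $r$ to $y$ ends with a segment of
this ear starting at one of the points where the ear is attached.
\end{enumerate}
\end{lemma}
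\begin{proof}
Put markers on $p$ and $q$ and go through the links from the last to the
first. At most two new points of the current link carry a marker. Cut the link
at each marked new joint and remove each line whose third point is marked. This
leaves at most three subpaths. Reserve a longest one. It has length at least
$(m-3)/3\geq 2665$. Now move each marker on a new point along the link to the
end which it can reach without using a reserved line. The lines traversed are
exactly the unreserved lines of the link.

Each marker describes a path ending in $\G_0$. Let $S$ be the union of these
two paths and $\G_0$. The part of $S$ in any link consists of at most two
paths hanging from its ends, so $S$ is a tree. Take the path from $p$ to $q$
in $S$ as the first ear. Its length is at least $m+1$. The lines traversed by
the markers and not yet used form a path, possibly empty, which we attach as
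an open ear. Next attach the remaining lines of $\G_0$ one at a time. Finally
attach the reserved subpaths in the original order of the links. They are
closed ears: a point of a reserved subpath other than its ends never carried a
marker, so it is not in $S$. This proves 1 and 2. An unreserved subpath
obtained by cutting a link is traversed by exactly one marker or by both.
Accordingly it is a subpath of the first ear or of the subsequent open ear.
This proves 3.

For 4 consider the last ear which has a line on the shortest path. If it came
after the ear of $y$, it would be closed and traversed completely,
contradicting 2. So the path lies in the part built up to and including the
ear of $y$, and the claim follows.
\end{proof}

\begin{proposition}\label{p:extension}
The function $D$ extends to $\G'$ in such a way that $\G'\in\K$.
\end{proposition}
\begin{proof}
The only trace of $p$ and of $q$ is $[0,m-1]$. We choose the other traces
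along the ears given by Lemma~\ref{l:ears}, maintaining the following:
\begin{quote}
$(*)$ if the trace of $z$ is not safe, then every line which is critical for
$z$ has already been tiled.
\end{quote}
This guarantees that ordinary steps are always possible.

To \emph{advance} along an ear from one of the points where it is attached, up
to a given joint, means the following. Divide this part of the ear into
successive \emph{pieces} of $28$ lines and a shorter remainder. On the first
line of a piece make an ordinary step. If the other $27$ lines form a block,
choose a dense trace at its far end such that (P) and (Q) hold, and apply
Lemma~\ref{l:block}. On all other lines make ordinary steps. The trace reached
at the end is dense.

We treat an open ear by advancing along all of it. In a closed ear we will
select a \emph{centre}, a subpath separated from both ends by at least $100$
lines. We advance from both ends up to the centre and then tile the centre.

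\medskip\noindent
{\bf Claim 1:} Advancing preserves $(*)$.

The traces given by Lemma~\ref{l:block} are safe. Let $y$ receive its trace in
an ordinary step on the line $M$. This trace is dense, so it is safe unless
$g(y)\in\{3,4,5,7\}$. Assume the latter, so that $D(p,y)+D(q,y)\leq m+7$. If
$D(q,y)\leq 7$, then $M$ is the last line of the shortest path from $q$ to $y$
by Lemma~\ref{l:ears}.4. By Lemma~\ref{l:valley} no other line is critical for
$y$. The case $D(p,y)\leq 7$ is symmetric. Otherwise $y$ is opposite neither
$p$ nor $q$. If a line other than $M$ is critical for $y$, then
$y=\pr_M(p)=\pr_M(q)$ by Lemma~\ref{l:valley}, and the trace of $y$ is safe by
Lemma~\ref{l:step}.

\medskip\noindent
{\bf Claim 2:} Every closed ear has a centre which can be tiled, preserving
$(*)$, for any dense traces at its ends. The centre is either a chain of
blocks, each tiled by Lemma~\ref{l:block}, or a path of length six on which
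all widths are at most $70$.

Let $y_0,\ldots,y_\ell$ be the joints of the ear. First suppose that
$g(y_j)\geq 70$ whenever $201\leq j\leq\ell-201$. As centre take the longest
chain of consecutive blocks in this range starting at $y_{201}$. It has more
than $2100$ joints. It contains a joint not opposite $p$ and a joint not
opposite $q$. For the first ear this holds because the ends of the centre have
distance at most $227$ from $p$ and $q$, respectively. For the other ears it
is condition 4 of Definition~\ref{d:K}.

We choose dense traces at the joints where two blocks meet. In doing so we can
prescribe membership of $a(y)+1$ and of $b(y)-1$ freely. Condition (P) relates
the two ends of a block, and it is vacuous for at least one block of the
chain. So, working from both ends of the chain towards that block, we can
satisfy (P) for all blocks. Independently we can satisfy (Q). Now
Lemma~\ref{l:block} applies to each block.

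Next suppose that $g(y_j)<70$ for some $j$ with $201\leq j\leq\ell-201$. By
Lemma~\ref{l:ears}.4 both $D(p,y_j)$ and $D(q,y_j)$ exceed $200$. Their sum is
at most $m+69$, so both are at most $m-132$. Hence no point on the subpath
from $y_{j-100}$ to $y_{j+100}$ is opposite $p$ or $q$. By
Lemma~\ref{l:valley} this subpath has $66$ consecutive steps along which both
$D(p,\cdot)$ and $D(q,\cdot)$ are strictly monotone.

If they move in the same direction, the width changes by two at each step. So
the $27$ lines at the wider end form a block. If they move in opposite
directions, the width of the joints is constant, and if it is at least $70$ we
again find a block. In both cases we take this block as centre; conditions (P)
and (Q) are vacuous.

If the constant width is less than $70$, take six of these lines as centre and
apply Lemma~\ref{l:narrow}, reversing the path if necessary. On one of its two
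lines in the centre, an inner joint is the projection of $q$ and not of $p$.
By Lemma~\ref{l:valley} it is the projection of $p$ on all other lines, so it
has no critical line. For the third point of a line of the centre, no other
line is critical, by the same lemma. So $(*)$ is preserved, and Claim 2 is
proved.

\medskip
We have now tiled all lines of $\G$, and we extend $D$ by
Lemma~\ref{l:traces}. It remains to check condition 4 of
Definition~\ref{d:K}. Every trace we chose meets every interval of $71$
positions. This gives the condition for the new link and the points of $\G$. A
new point is opposite no joint of the new link. For new points and old links
it suffices by Lemma~\ref{l:ears}.3 to prove the following.

\medskip\noindent
{\bf Claim 3:} Let $x\in\{x_i,x_i'\}$ be a new point of $\G'$. A subpath $R$
of an ear all of whose joints are opposite $x$ has fewer than $700$ joints.

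By assertions 2 and 3 of Lemma~\ref{l:block}, $R$ contains none of the blocks
to which that lemma was applied. So at most $54$ of its joints belong to the
centre, if there is one.

Consider the part of $R$ in a section along which we advanced. Apart from at
most $27$ lines at either end, it consists of complete pieces. Each of these
pieces has a joint of width less than $70$, so all its joints $y$ have width
at most $125$. As $y$ is opposite $x$, its window contains $i-1$ or $i$. Hence
\[a(y)\in[i-125,i]\qquad\mbox{and}\qquad b(y)\in[i-1,i+124].\]
If $i>125$, none of these joints is opposite $p$, and $D(p,\cdot)$ takes at
most $126$ values on them. If $i\leq 125$, the same is true for $q$. By
Lemma~\ref{l:valley} each value is taken at most twice, so the complete pieces
have at most $252$ joints. There are at most two such sections. Altogether $R$
has at most $2(252+54)+54<700$ joints.
\end{proof}

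\begin{theorem}\label{t:polygon}
For every even $n\geq 16000$ there is a countable generalized $n$-gon with
three points on each line and infinitely many lines through each point.
\end{theorem}
\begin{proof}
Start with $\G_0$ as in Remark~\ref{r:start} and apply
Proposition~\ref{p:extension} repeatedly. With the usual bookkeeping we can
arrange that every non-induced pair eventually becomes induced. Let $\G$ be
the union of the resulting chain. In $\G$ every pair with $D(x,y)\leq m-1$
satisfies $D(x,y)=d(x,y)$. By condition 3 of Definition~\ref{d:K}, every point
therefore has distance at most $m-1$ from some point of any given line. So the
incidence graph of $\G$ has diameter at most $n$. It contains a cycle, and by
condition 1 it has girth at least $2n$. Hence its diameter is $n$ and its
girth is $2n$.

Let $M$ be a line. A vertex of a fixed cycle of the incidence graph which is
farthest from $M$ is reached from $M$ by two shortest paths. So it is a line
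$M'$ at distance $n$ from $M$. The shortest path from a point of $M$ to $M'$
avoids $M$. Thus every point lies on at least two lines. This fails at every
finite stage, so $\G$ is infinite. As the diameter and the lines are finite,
some point lies on infinitely many lines.

Opposite points of a generalized polygon lie on the same number of lines. Any
two points of $M$ are both opposite the projection of the third one to $M'$.
Since $\G$ is connected, every point lies on infinitely many lines.
\end{proof}

\section{Model theoretic properties}

We view a polygon as a structure in the language of incidence. Generalized
$n$-gons with three points on each line and infinitely many lines through each
point form an elementary class. In such a polygon the number of lines through
a point equals the cardinality of the polygon. So the L\"owenheim--Skolem
theorem gives:

\begin{corollary}\label{c:cardinals}
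For every even $n\geq 16000$ and every infinite cardinal $t$ there is a
generalized $n$-gon of order $(2,t)$.\qed
\end{corollary}

Now let $m\geq 2$ be arbitrary and let $\G$ be any thick generalized $2m$-gon
with three points on each line. Fix a point $p$. Let $T$ be the set of lines
through $p$ and $\Omega$ the set of points opposite $p$.

For $x\in\Omega$ and $i\in T$ let $\pi_i(x)$ be the projection of $x$ to $i$.
It is one of the two points of $i$ different from $p$. The shortest path from
$x$ to $\pi_i(x)$ starts with a line through $x$, which we call its
\emph{$i$-line}. Every line through $x$ is the $i$-line for exactly one $i$.
The $i$-line consists of $x$, a point $u_i(x)$ at distance $m-1$ from $p$, and
a second point of $\Omega$, which we denote by $x\cdot i$. It is also the
$i$-line of $x\cdot i$. For $x,y\in\Omega$ put
\[\Delta(x,y)=\{i\in T\colon \pi_i(x)\neq\pi_i(y)\}.\]
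Since each $\pi_i$ takes only two values, $\Delta(x,z)$ is the symmetric
difference of $\Delta(x,y)$ and $\Delta(y,z)$. The parity law from the
introduction reads as follows:

\begin{lemma}\label{l:parity}
For $x\in\Omega$ and $i\in T$ we have $\Delta(x,x\cdot i)=T\setminus\{i\}$.
\end{lemma}
\begin{proof}
Clearly $\pi_i(x\cdot i)=\pi_i(x)$. If $\pi_j(x\cdot i)=\pi_j(x)$, this point
has distance $m-1$ from two points of the $i$-line of $x$. So it has distance
$m-2$ from $u_i(x)$. The path of length $m-1$ from $p$ to $u_i(x)$ is unique,
whence $j=i$.
\end{proof}

\begin{proposition}
If $\G$ is infinite, then its theory has the independence property. In
particular it does not have finite Morley rank.
\end{proposition}
\begin{proof}
The set $T$ is infinite. Fix $x\in\Omega$. By Lemma~\ref{l:parity} we have
\[\Delta(x,x\cdot i_1\cdots i_{2k})=\{i_1,\ldots,i_{2k}\}\]
for distinct $i_1,\ldots,i_{2k}\in T$. So the definable family
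$(\Delta(x,y))_{y\in\Omega}$ cuts out all subsets of any finite subset of $T$.
\end{proof}

\section{Hexagons}

We keep the notation of the previous section and assume $m=3$. Thus $u_i(x)$
is the common neighbour of $x$ and $\pi_i(x)$. Let $N_i(x)$ be the line
joining $u_i(x)$ and $\pi_i(x)$. We will use that two points at distance $2$
have a unique common neighbour, and that two opposite points are joined by
exactly one path of length $3$ for each line through either of them.

\begin{lemma}\label{l:opposite}
Suppose that $T$ is infinite, that $x,y\in\Omega$ are opposite and that
$\Delta(x,y)$ is finite. Then $N_i(x)=N_i(y)$ for all but finitely many
$i\in T$.
\end{lemma}
\begin{proof}
Let $x,v,w,y$ be the joints of a path which starts with the $i$-line of $x$
and ends with the $j$-line of $y$. The map $i\mapsto j$ is a permutation of
$T$. So it suffices to show that $N_i(x)=N_i(y)$ whenever
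$i,j\notin\Delta(x,y)$.

If $v,w\in\Omega$, then $\Delta(x,y)$ is cofinite by Lemma~\ref{l:parity},
which is not the case. Suppose $v\in\Omega$ and $w\notin\Omega$. Then
$v=x\cdot i$ and $w=u_j(y)$. Since $w$ is a common neighbour of $v$ and
$\pi_j(y)$, we have $\pi_j(v)=\pi_j(y)$ and $w=u_j(v)$. As $w$ is not
collinear with $x$, this forces $j\neq i$. Now Lemma~\ref{l:parity} gives
$\pi_j(x)\neq\pi_j(v)=\pi_j(y)$, contradicting $j\notin\Delta(x,y)$. The case
$v\notin\Omega$, $w\in\Omega$ is symmetric.

Hence $v=u_i(x)$ and $w=u_j(y)$ both have distance $2$ from $p$. The third
point of the line $vw$ is then collinear with $p$, so it equals both
$\pi_i(x)$ and $\pi_j(y)$. Thus $i=j$ and $N_i(x)=vw=N_i(y)$.
\end{proof}

\begin{lemma}\label{l:neighbours}
If $z\in\Omega$ and $i,k,l\in T$ are distinct, then
$N_i(z\cdot k)\neq N_i(z\cdot l)$.
\end{lemma}
\begin{proof}
The points $y=z\cdot k$ and $y'=z\cdot l$ have distance $2$, with common
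neighbour $z$. If $N_i(y)=N_i(y')$, then $y'$ has distance at most $2$ from
both $y$ and $u_i(y)$. So the $i$-line of $y$ contains a point collinear with
$y'$, which must be $z$. But $z$ lies on the $k$-line of $y$, and $k\neq i$.
\end{proof}

\begin{theorem}\label{t:hexagon}
Every thick generalized hexagon with three points on each line is finite.
\end{theorem}
\begin{proof}
Otherwise $T$ is infinite. Choose $x\in\Omega$ and distinct
$i_1,i_2,i_3\in T$, and put $z=x\cdot i_1\cdot i_2\cdot i_3$. Then $x$ and $z$
are joined by a path of length $3$, so they are opposite. Moreover
$\Delta(x,z)=T\setminus\{i_1,i_2,i_3\}$.

For every $k\in T$ the set $\Delta(x,z\cdot k)$ is finite. If two different
points $z\cdot k$ and $z\cdot l$ were opposite $x$, then by
Lemma~\ref{l:opposite} we would have $N_i(z\cdot k)=N_i(x)=N_i(z\cdot l)$ for
almost all $i$, contradicting Lemma~\ref{l:neighbours}. So for all but at most
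one $k$, the projection of $x$ to the $k$-line of $z$ is $z\cdot k$. By
symmetry, for all but at most one $i$, the projection of $z$ to the $i$-line
of $x$ is $x\cdot i$.

Consequently all but at most two of the paths of length $3$ from $x$ to $z$
have all their joints in $\Omega$. If such a path starts with the $i$-line of
$x$, then $z=x\cdot i\cdot j\cdot k$ for some $j,k\in T$. By
Lemma~\ref{l:parity} the symmetric difference of $\{i\}$, $\{j\}$ and $\{k\}$
equals $\{i_1,i_2,i_3\}$, so $i\in\{i_1,i_2,i_3\}$. Therefore $x$ lies on at
most five lines, a contradiction.
\end{proof}

A finite thick generalized hexagon of order $(2,t)$ has $t\in\{2,8\}$, and
these hexagons were determined by Cohen and Tits \cite{CT}, see also
\cite{VM}. Hence we obtain:

\begin{corollary}
Up to isomorphism there are exactly three thick generalized hexagons with
three points on each line: the split Cayley hexagon $H(2)$, its dual, and the
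dual twisted triality hexagon $T(2,8)$.\qed
\end{corollary}

\end{document}
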